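\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}\,}
\def\tr{\mathrm{Tr}\,}
\def\ts{{\mathsf t}}
\def\rs{{\mathsf r}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\sv{\mathrm{n}}

\begin{document}

\title[Bounds on wavepacket spreading in the Anderson model]
{Power-law upper bounds on wavepacket spreading in the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the Anderson model on $\Z^d$, in every dimension and at every
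nonzero disorder, the entire wavepacket stays until time $T$ in a ball of radius
$T^\beta$, with $\beta<1$, up to an exponentially small tail. The single-site
distribution may be uniform, or any distribution comparable to it. There is no
energy cutoff and no time average. Thus the transport exponents of all moments
are bounded by one number less than $1$, whether or not the spectrum has a
continuous part. The proof counts the open channels of an absorbing slab. This
count is a multidimensional counterpart of a length scale of Killip, Kiselev and Last.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=\Delta+V$ be a Schr\"odinger operator on $\ell^2(\Z^d)$, where
$(\Delta u)(x)$ is the sum of $u$ over the nearest neighbors of $x$. The
spreading of the wavepacket $e^{-itH}\delta_0$ is measured by the outside
probabilities and the moments,
\[
P(R,t)=\sum_{|x|\ge R}|(e^{-itH}\delta_0)(x)|^2,\qquad
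M_p(t)=\sum_x|x|^p|(e^{-itH}\delta_0)(x)|^2 .
\]
Here $|x|$ is the maximum norm. The ballistic bound $M_p(t)=O(t^p)$ holds for
every potential. Continuity of spectral measures gives lower bounds on the
spreading \cite{Gu,La}. Much less is known about upper bounds which improve on
the ballistic power.

Killip, Kiselev and Last \cite{KKL} found such a bound for a portion of the
wavepacket, in terms of solutions of a one-dimensional eigenvalue equation, and
applied it to the Fibonacci Hamiltonian. They left open the control of the
fastest portion, on which the moments depend. In one dimension this was achieved
by Damanik and Tcheremchantsev \cite{DT1,DT2} through the growth of transfer
matrices, and the fastest rate for the Fibonacci Hamiltonian is now known
\cite{DGY}. In higher dimensions the growth of transfer matrices does not help.
A wave has many channels available, and one fast channel is enough to make
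the high moments grow almost ballistically.

Our aim is to control the fastest portion for the basic multidimensional
example, the Anderson model. Throughout, $d\ge2$, $\lambda>0$, and the $V(x)$ are
independent with a common density $g$ such that
\begin{equation}\label{law}
g=0\ \text{ outside }J=[-\lambda,\lambda],\qquad 0<g_-\le g\le g_+<\infty\ \text{ on }J.
\end{equation}
The spectrum is almost surely $[-E_*,E_*]$, where $E_*=2d+\lambda$.

This model is localized at large disorder and near the edges of the spectrum
\cite{FS,AM,ASFH}. For the uniform distribution, recent work shows that the
spectrum is pure point at every disorder if $d=2$ \cite{O2}, and has an
absolutely continuous part at weak disorder if $d\ge3$ \cite{O1}. Pure point
spectrum implies $M_2(t)=o(t^2)$ \cite{Si}, but by itself no smaller power
\cite{DJLS}. At weak disorder, diffusion has been derived on long finite time
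scales \cite{ESY,BDH}, and diffusion at fixed weak disorder in $d=3$ is the
subject of the preprint \cite{QD}. A bound on the entire wavepacket must hold at
all energies, including the mobility edges, where neither localization methods
nor weak disorder methods apply. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{law}. There are $\beta<1$ and $C<\infty$, depending only on $d$
and $g$, such that for all $T\ge1$ and $R\ge0$,
\begin{equation}\label{maineq}
\E\sup_{|t|\le T}P(R,t)\le C\exp(-R/T^\beta).
\end{equation}
\end{theorem}

\begin{corollary}\label{mom}
For all $p>0$ and $T\ge1$ we have $\E\sup_{|t|\le T}M_p(t)\le C_pT^{\beta p}$.
Almost surely, for all $p>0$,
\[
\limsup_{t\to\infty}\frac{\log M_p(t)}{p\log t}\le\beta<1 .
\]
\end{corollary}

\noindent{\it Remarks.} 1. The gain is a power of $t$, and the power does not
depend on $p$. This cannot be obtained from bounds on a fixed moment. Even
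$M_2(t)=O(t)$, interpolated with the ballistic bound, gives only the exponent
$1-1/p$.\\
2. For the uniform distribution at weak disorder and $d\ge3$, the results of
\cite{O1} and \cite{Gu,La} bound the time-averaged exponents from below by $1/d$.
The spreading is then strictly between localized and ballistic, for all moments.\\
3. The exponent $\beta$ is not explicit. We expect that any $\beta>1/2$ will do,
but we do not prove this.\\
4. For free fermions with one-particle Hamiltonian $H$, \eqref{maineq} is an
anomalous Lieb--Robinson bound, of the kind proved for the Fibonacci chain in
\cite{DLLY}.\\

Theorem~\ref{main} follows from an improvement, at all energies, of the decay
rate $c\eta$ in the Combes--Thomas estimate \cite{CT}.

\begin{theorem}\label{green}
There are $\beta_0<1$ and $C,c>0$ such that for all $E\in\R$, $0<\eta\le1$ and
$0\le R\le\eta^{-2}$,
\[
\E\sum_{|x|\ge R}|\langle\delta_x,(H-E-i\eta)^{-1}\delta_0\rangle|^2
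\le C\eta^{-2}\exp(-c\eta^{\beta_0}R).
\]
\end{theorem}

We now describe the quantity behind these bounds. Consider the model on the
cylinder $\Z\times(\Z/W\Z)^{d-1}$ and put $N=W^{d-1}$. Write $u_n\in\C^N$ for
the restriction of a function $u$ to the $n$th layer. The flux from layer $n$ to
layer $n+1$ is
\[
j_n(u)=-\Im\langle u_n,u_{n+1}\rangle ,
\]
with inner products linear in the second argument. The solutions
$(u_0,\dots,u_{\ell+1})$ of $Hu=zu$ on the layers $1,\dots,\ell$ form a space of
dimension $2N$. For $\Im z>0$ and $0<\delta<1$, let $\nu_\ell(z,\delta)$ be the
largest dimension of a subspace on which the Hermitian form
\begin{equation}\label{form}
j_\ell-\delta^2j_0
\end{equation}
is positive definite. We call it the \emph{number of open channels}.

\begin{theorem}\label{chan}
Let $0<E_1<E_*$ and $b>0$. There are $q,C,W_0>0$ such that
\[
\E\nu_\ell(E+i\eta,\tfrac12)\le CN\eta^{-q}\ell^{-q-b}
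\]
for all $W\ge W_0$, $\ell\ge2$, $|E|\le E_1$ and $0<\eta\le1$.
\end{theorem}

\noindent{\it Remark.} The form \eqref{form} equals
$(1-\delta^2)j_0-\eta\sum_{n=1}^\ell\|u_n\|^2$. Suppose that $N=1$, and evaluate
this expression on solutions at the real energy $E$. In the notation of
\cite{KKL}, it then has a positive direction exactly when
$\eta\max_\theta\|u_\theta\|_\ell\min_\theta\|u_\theta\|_\ell<(1-\delta^2)/2$.
So the length at which the last channel closes plays the role of their
characteristic scale.\\

The proof has three ingredients. First, a random slab cannot transmit a family
of waves almost perfectly into a prescribed family of the same size. The reason
is time reversal symmetry, much as in Carne's bound for reversible Markov chains
\cite{Ca}. We measure the loss in the Hilbert--Schmidt norm, in which it does not
depend on $N$. Second, these losses multiply along a chain of slabs, if the slabs
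are separated by buffers which suppress repeated reflections. Third, analyticity
in $z$ converts the extra attenuation into a bound at smaller $\eta$. The result
is a fixed reduction of speed at every scale. This last mechanism resembles the
Aizenman--Burchard bound on the dimension of random curves \cite{AB}.

In Section 2 we relate open channels to scattering matrices. Section 3 contains a
local estimate on resonances, and Section 4 the loss in one slab.
Theorem~\ref{chan} is proved in Section 5, and the other results in Section 6.

\section{Open channels and scattering matrices}

A \emph{slab} consists of $\ell\ge2$ consecutive layers of the cylinder, which we
label $1,\dots,\ell$. We allow the imaginary part of the energy to depend on the
site. Given numbers $\Gamma_x>0$, consider
\begin{equation}\label{ef}
u_{n+1}+u_{n-1}+H_nu_n=(E+i\Gamma_n)u_n,\qquad 1\le n\le\ell .
\end{equation}
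Here $H_n$ is the real symmetric matrix of $H$ within layer $n$, and $\Gamma_n$
is diagonal. We define $\nu(\delta)$ by \eqref{form} as before. Pairing
\eqref{ef} with $u_n$ gives
\begin{equation}\label{flux}
j_{n-1}-j_n=\langle u_n,\Gamma_nu_n\rangle\ge0 .
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[i)] $\nu(\delta)$ does not increase if $\delta$ is increased or the slab is
enlarged.
\item[ii)] If a slab is divided into two slabs, with counts $\nu'$ and $\nu''$,
then $\nu(\delta_1\delta_2)\le\nu'(\delta_1)+\nu''(\delta_2)$.
\item[iii)] $\nu_\ell(E+i\eta,\delta)=0$ if $\eta\le1$ and $\ell\ge C_\delta/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of positive squares of a Hermitian form is monotone and subadditive.
By \eqref{flux}, enlarging the slab decreases \eqref{form}. Increasing $\delta$
replaces \eqref{form} by a convex combination of itself and $j_\ell-j_0\le0$.
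This gives i). Part ii) follows from
\[
j_\ell-\delta_1^2\delta_2^2j_0=(j_\ell-\delta_2^2j_n)+\delta_2^2(j_n-\delta_1^2j_0).
\]
Finally, $j_0-j_2=\eta(\|u_1\|^2+\|u_2\|^2)\ge2\eta j_1\ge2\eta j_2$. Hence
$\nu_2(E+i\eta,(1+2\eta)^{-1/2})=0$, and iii) follows from i) and ii).
\end{proof}

We write $A^T$ for the transpose, $\bar A$ for the entrywise conjugate, and
$\|A\|_2$ for the Hilbert--Schmidt norm. The number of singular values of $A$
greater than $s$ is denoted by $\sv(A,s)$.

A \emph{frame} is a point of the Siegel half-space, that is, an $N\times N$
matrix $Z=Z^T$ with $Y=\Im Z>0$ (see \cite{FHS} for its use in this context).
A frame placed between layers $n$ and $n+1$ defines wave amplitudes
\[
w_n^+=\tfrac12Y^{-1/2}(u_{n+1}-Zu_n),\qquad
w_n^-=\tfrac12Y^{-1/2}(u_{n+1}-\bar Zu_n).
\]
They satisfy $w_n^+-w_n^-=-iY^{1/2}u_n$ and $j_n=\|w_n^+\|^2-\|w_n^-\|^2$.

Place frames $Z_0$ and $Z_1$ at the left and right ends of a slab. The incoming
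amplitudes are $w=(w_0^+,w_\ell^-)$ and the outgoing ones are
$(w_0^-,w_\ell^+)$. We have
\[
u_0=Z_0^{-1}(u_1-2Y_0^{1/2}w_0^+),\qquad
u_{\ell+1}=\bar Z_1u_\ell+2Y_1^{1/2}w_\ell^- .
\]
So \eqref{ef} becomes $\cH u=-2Fw$. Here $\cH$ is the restriction of
$H-E-i\Gamma$ to the slab, with $Z_0^{-1}$ added in the first layer and
$\bar Z_1$ in the last. The vector $Fw$ equals $-Z_0^{-1}Y_0^{1/2}w_0^+$ in the
first layer, $Y_1^{1/2}w_\ell^-$ in the last, and zero elsewhere. The matrix
$\cH$ is symmetric and has negative definite imaginary part. Put $G=\cH^{-1}$.
The outgoing amplitudes are $Sw$, where
\begin{equation}\label{FL}
S=\begin{pmatrix}\rs&\ts^T\\ \ts&\rs'\end{pmatrix}=S_0+2iF^TGF
\end{equation}
and $S_0=(1-2iY_0^{1/2}Z_0^{-1}Y_0^{1/2})\oplus1$. This is a form of the
Fisher--Lee relation \cite{FL}. The symmetry $S^T=S$ expresses invariance under
time reversal.

Put $\psi_x=F^TG\delta_x$, so that $u(x)=-2\psi_x^Tw$. Summing \eqref{flux} gives
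$1-S^*S=4\sum_x\Gamma_x\bar\psi_x\psi_x^T$. In particular $\|S\|\le1$. We
conjugate this identity and differentiate \eqref{FL} to obtain
\begin{equation}\label{ward}
1-SS^*=4\sum_x\Gamma_x\psi_x\psi_x^*,\qquad
\frac{\partial S}{\partial\Gamma_x}=-2\psi_x\psi_x^T .
\end{equation}

The next lemma is a matrix version of conjugate matching in circuit theory.

\begin{lemma}\label{match}
For any frames, $\sv(\ts,\delta)\le\nu(\delta)$. There are frames, called
\emph{matched}, for which $\rs=\rs'=0$. For these, $\sv(\ts,\delta)=\nu(\delta)$
for all $\delta$. In particular $\nu(\delta)\le N$.
\end{lemma}

\begin{proof}
If $w_\ell^-=0$, then $j_\ell=\|\ts w_0^+\|^2$ and $j_0\le\|w_0^+\|^2$. This
gives the inequality.

Let $Z$ be a frame. If $u_n=Zu_{n-1}$, then $u_{n+1}=Z'u_n$ with the frame
$Z'=E+i\Gamma_n-H_n-Z^{-1}$. Since $\Im Z'\ge\Gamma_n$, two such forward steps map
all frames into a compact convex set of frames. If $u_{n+1}=\bar Zu_n$, then
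$u_n=\bar Z''u_{n-1}$, where $\bar Z''=(E+i\Gamma_n-H_n-\bar Z)^{-1}$ and $Z''$ is
a frame. Starting from $Z_1$, take $\ell$ backward steps to define $Z_0$, and then
$\ell$ forward steps. By Brouwer's theorem this map has a fixed point. For the
resulting frames, $w_\ell^-=0$ implies $w_0^-=0$, and $w_0^+=0$ implies
$w_\ell^+=0$. Thus $\rs=\rs'=0$, and \eqref{form} equals
\[
\big(\|\ts w_0^+\|^2-\delta^2\|w_0^+\|^2\big)
-\big(\|w_\ell^-\|^2-\delta^2\|\ts^Tw_\ell^-\|^2\big).
\]
The second bracket is positive definite, so $\nu(\delta)=\sv(\ts,\delta)$.
\end{proof}

We take the lexicographically smallest fixed point. Then the matched frames are
Borel functions of the potential in the slab.

The last lemma of this section trades attenuation for a smaller $\eta$.

\begin{lemma}\label{resc}
Let $1<A<A'$. There is $D=D(A,A')$ such that
\[
\E\nu_\ell(E+i\eta/A,\delta)\le\frac{2AA'}{A'-A}\,
\sup_{|E'-E|\le D\eta}\E\nu_\ell(E'+i\eta,\delta^{A'}).
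\]
\end{lemma}

\begin{proof}
Fix the potential. Let $z_0=E+i\eta/A$ and $m=\nu_\ell(z_0,\delta)$. Take the
frames matched at $z_0$, and keep them fixed while $z$ varies. Then $\ts(z)$ is an
analytic contraction in the upper half-plane. Let $\tau(z)$ be its compression to
the $m$ leading left and right singular vectors of $\ts(z_0)$. By
Lemma~\ref{match},
\[
|\det\tau(z_0)|\ge\delta^m,\qquad
|\det\tau(z)|\le\min\big\{1,\delta^{A'(m-\nu_\ell(z,\delta^{A'}))}\big\}.
\]
Let $\mu$ be the harmonic measure of the strip $0<\Im z<\eta$ seen from $z_0$. It
gives mass $1/A$ to the upper boundary. Choose $D$ so that the segment
$I=[E-D\eta,E+D\eta]+i\eta$ has mass $\frac12(1/A+1/A')$. Since $\log|\det\tau|$
is subharmonic and nonpositive,
\[
m\ge A'\int_I\big(m-\nu_\ell(z,\delta^{A'})\big)\,d\mu(z).
\]
Hence $\frac m2(1/A-1/A')\le\int_I\nu_\ell(z,\delta^{A'})\,d\mu(z)$. Now take
expectations.
\end{proof}

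\section{A bound on resonances}

We show here that a definite part of the intensity of any wave is carried by
sites at which the potential can be tuned to a resonance.

Fix a slab with frames. For each site $y$, the Schur complement formula gives
\begin{equation}\label{schur}
G_{yy}=\frac1{V(y)-\Sigma_y},\qquad G\delta_y=G_{yy}e,\qquad G=G'+G_{yy}ee^T ,
\end{equation}
where $\Sigma_y$, $e$ and $G'$ do not depend on $V(y)$, and $\Im\Sigma_y>0$. Let
\[
\omega_y=\int_J\Im\frac1{v-\Sigma_y}\,dv\in(0,\pi).
\]
This is the angle under which $J$ is seen from $\Sigma_y$.

{From} now on fix $E_2\in(E_1,E_*)$, and $\lambda'\in(0,\lambda)$ with
$E_2<2d+\lambda'$. Let $B=B(x)$ be the cube $\{y:|y-x|\le L\}$, and let $B^\circ$
be the concentric cube of radius $L-1$. As $L\to\infty$, the eigenvalue
distribution of the restriction $\Delta_{B^\circ}$ tends to a measure with support
$[-2d,2d]$, while $|B\setminus B^\circ|=O(L^{d-1})$. We may therefore fix $L\ge4$
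so that for all $|E|\le E_2$,
\begin{equation}\label{count}
\#\{\text{eigenvalues of $\Delta_{B^\circ}$ in }(E-\lambda',E+\lambda')\}
\ge|B\setminus B^\circ|+2 .
\end{equation}
We assume $W\ge W_0=2L+3$. No constant below depends on $W$ or on the frames. We
write $\|u\|_B$ for the $\ell^2$ norm over $B$.

\begin{proposition}\label{reson}
For every $\varepsilon>0$ there are $C,\Gamma_*>0$ with the following property.
Let $|E|\le E_2$ and $\max\Gamma\le\Gamma_*$. Let $B=B(x)$ lie in the slab and
avoid its first and last layers. Let $u=G\xi$, where $\xi$ is a fixed vector
vanishing on $B$. Then
\[
\E|u(x)|^2\le C\sum_{y\in B}\E\omega_y^2|u(y)|^2+\varepsilon\,\E\|u\|_B^2 .
\]
\end{proposition}

\begin{proof}
We prove this with the potential outside $B$ held fixed, so that $\E$ is the
average over $v=V|_B\in J^B$. If the claim fails, there is a sequence of such
situations in which $\max\Gamma\to0$, $E$ converges, and
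\begin{equation}\label{contra}
\E\|u\|_B^2=1,\qquad\E|u(x)|^2>\varepsilon,\qquad
\sum_{y\in B}\E\omega_y^2|u(y)|^2\to0 .
\end{equation}
We identify the cubes by translation, suppress the index of the sequence, and pass
to subsequences freely. We will use the resolvent identity in the form
\begin{equation}\label{rid}
u_v-u_{v'}=\sum_{y\in B}(v'_y-v_y)\,u_{v'}(y)\,G(v)\delta_y .
\end{equation}

\emph{Step 1: there is $y\in B^\circ$ with $\E\omega_y\ge c>0$.} The argument is
that of Wegner's lower bound on the density of states \cite{We}. Set $v_y=s$ for
all $y\in B^\circ$, and follow $\arg\det\cH$ as $s$ goes from $-\lambda'$ to
$\lambda'$. Deleting one site from a matrix with negative definite imaginary part
multiplies its determinant by a diagonal entry of the inverse. This entry lies in
the upper half-plane, so the increment of the argument changes by at most $\pi$.
Deleting all of $B\setminus B^\circ$ leaves the direct sum of
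$\Delta_{B^\circ}+s-E-i\Gamma$ and a matrix independent of $s$. Each eigenvalue of
$\Delta_{B^\circ}-i\Gamma$ contributes a positive increment, and for those which
tend to the interval in \eqref{count} the contribution tends to $\pi$. Hence
$\arg\det\cH$ eventually increases by at least $\pi$, whatever the potential on
$B\setminus B^\circ$.

Since $\partial_{v_y}\arg\det\cH=\Im G_{yy}>0$, the increment is also at least
$\pi$ between any $v^-\in[-\lambda,-\lambda']^{B^\circ}$ and any
$v^+\in[\lambda',\lambda]^{B^\circ}$. Pass from $v^-$ to $v^+$ one coordinate at a
time. The step at $y$ contributes at most $\omega_y$, evaluated at the
intermediate configuration. Averaging uniformly over $v^\pm$ and using $g\ge g_-$,
we get $\pi\le C\sum_{y\in B^\circ}\E\omega_y$.

\emph{Step 2: $u(x)\to0$ almost everywhere on $J^B$.} Let $Q(v)$ be $\det\cH$,
normalized by $\max_{J^B}|Q|=1$. By Cramer's rule, $Q$, $Qu(y)$ and $QG_{yy'}$,
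for $y,y'\in B$, are polynomials of degree at most one in each variable. By
\eqref{contra}, the $Qu(y)$ are bounded in this finite-dimensional space. If
$\Im v_y\le-s<0$ for all $y\in B$, then $\cH$ is invertible and
$\Im G\ge sG^*\chi_BG$, whence
\begin{equation}\label{diss}
\|\chi_BG\chi_B\|\le1/s .
\end{equation}
So the $QG_{yy'}$ are bounded too, and we may assume that all these polynomials
converge. The limit of $Q$ is nonzero, and by Hurwitz's theorem it does not vanish
when all $\Im v_y<0$. Thus $u(y)$ and $G_{yy'}$ converge to rational functions
$u^\infty(y)$ and $G^\infty_{yy'}$, both there and almost everywhere on $J^B$.

Step 1 and \eqref{contra} force $u^\infty(y)\equiv0$ for some $y\in B^\circ$.
Indeed, otherwise $u^\infty(y)\ne0$ almost everywhere, while $\omega_y$ is bounded
below with probability bounded below. Let $y'\in B^\circ$ be a neighbor of $y$.
Then
\[
0=\partial_{v_{y'}}u^\infty(y)=-G^\infty_{yy'}u^\infty(y').
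\]
We claim that $G^\infty_{yy'}\not\equiv0$. Take $v\equiv-is$ with $s$ large. Row
$y'$ of $\cH G=1$, together with \eqref{diss}, gives
$G_{y''y'}=G_{y'y''}=is^{-1}\delta_{y'y''}+O(s^{-2})$ for $y''\in B$. Row $y$ then
gives $G_{yy'}=s^{-2}+O(s^{-3})$, uniformly along the sequence. This proves the
claim, so $u^\infty(y')\equiv0$. Since $B^\circ$ is connected,
$u^\infty(x)\equiv0$.

It remains to exclude that $|u(x)|^2$ concentrates on events of small probability.
Let $r_y$ be the distance from $v_y$ to the nearer endpoint of $J$, and let
$k_y=\|G(v)\delta_y\|_B$.

\emph{Step 3: for $y\in B$,}
\begin{equation}\label{tight}
\E\big[r_y^2k_y^2|u(y)|^2;\ \omega_y\le1\big]\le C .
\end{equation}
If $\omega_y\le1$, then $|v_y-\Sigma_y|\ge r_y$. Otherwise the interval
$[v_y-r_y,v_y+r_y]\subset J$ would be seen from $\Sigma_y$ under an angle greater
than $\pi/2$. Let $v'$ be obtained from $v$ by resampling $v_y$. With conditional
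probability at least $\lambda g_-$ we have $|v_y'-v_y|\ge r_y/2$. In that case
\eqref{rid} and \eqref{schur} give
\[
\|u_v-u_{v'}\|_B=\frac{|v_y'-v_y|\,|v_y-\Sigma_y|}{|v_y'-\Sigma_y|}\,k_y|u_v(y)|
\ge\tfrac13r_yk_y|u_v(y)| .
\]
Since $\E\|u_v-u_{v'}\|_B^2\le4$, this proves \eqref{tight}.

\emph{Step 4.} Call a sequence of events $\cX$ \emph{heavy} if their probabilities
tend to zero while $\E[\|u\|_B^2;\cX]$ stays bounded below. By \eqref{contra} and
Step 2, the events $\{|u(x)|^2\ge\frac\varepsilon4(1+\|u\|_B^2)\}$ are heavy.

Let $|y-x|\le2$. The equation $\cH u=0$ at the site $y+(1,0,\dots,0)$ expresses
$u(y)$ as a bounded combination of values of $u$ at sites with larger first
coordinate, within distance $2$ of $y$. One of these sites $y'$ has
$|u(y')|\ge c|u(y)|$. Apply this twice, starting from $x$. There are finitely many
possible outcomes. So we find a fixed set $\cY\subset B$ of three sites and a heavy
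sequence $\cX$ on which $\|u\|_B\le C|u(y)|$ for $y\in\cY$. By \eqref{contra}, $\cX$
stays heavy if we also require $\omega_y\le1$ for $y\in\cY$. By \eqref{tight} and
Chebyshev's inequality, we may then assume that on $\cX$,
\[
\|u\|_B\le C_1|u(y)|\quad\text{and}\quad r_yk_y\le C_1\qquad(y\in\cY).
\]

Let $0<\kappa<\lambda$. Consider first the part of $\cX$ where $r_y\ge\kappa$ for
some $y\in\cY$. Choose $v'$ with $\|u_{v'}\|_B\le1$. By \eqref{rid} and the symmetry
of $G$, we have $|u_v(y)|\le1+2\lambda k_y\le1+2\lambda C_1/\kappa$. So $\|u\|_B$ is
bounded on this part, and its contribution to $\E[\|u\|_B^2;\cX]$ tends to zero.

On the rest of $\cX$, define $v'\in J^B$ by moving each $v_y$, $y\in\cY$, away from
the nearer endpoint, so that $r_y$ is multiplied by $\lambda/\kappa$. This map is
injective and has Jacobian $(\lambda/\kappa)^3$. By \eqref{rid},
$\|u_v\|_B\le(1+3C_1\lambda/\kappa)\|u_{v'}\|_B$. So this part contributes at most
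\[
(g_+/g_-)^3(\kappa/\lambda)^3(1+3C_1\lambda/\kappa)^2=O(\kappa).
\]
As $\kappa$ is arbitrary, $\cX$ is not heavy, a contradiction.
\end{proof}

\section{A bound on averaged transmission}

Suppose that most channels of a slab are closed at absorption $\Lambda\eta$.
Ballistic motion would allow a loss of order only $\Lambda^{-1}$ at absorption
$\eta$. The next result gives a much larger loss for the averaged transmission.

\begin{proposition}\label{gain}
There are $c_0\in(0,1)$ and $\Gamma_*>0$ such that the following holds for
$\Lambda>1$, $h\ge h_0(\Lambda)$, $|E|\le E_2$ and $\Lambda\eta\le\Gamma_*$. Let
$\ts$ be the transmission matrix, at $E+i\eta$, of a slab of length $3h$ with
arbitrary nonrandom frames. Then for every nonrandom matrix $0\le\rho\le1$,
\[
\|\E\ts\rho\ts^*\|_2\le\max\big\{e^{-\gamma}\|\rho\|_2,\ 4\sqrt{n_*}\big\},
\]
where $\gamma=\Lambda^{c_0-1}/16$ and $n_*=\E\nu_h(E+i\Lambda\eta,\frac12)$.
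\end{proposition}

For the proof, fix a Hermitian $2N\times2N$ matrix $f$ and put
\[
\cE=\tr f^2+\tr(\bar fSfS^*),\qquad\phi_x=\bar f\psi_x,\qquad
D_x=\bar\phi_x+S^*\phi_x .
\]
By \eqref{ward},
\begin{equation}\label{deriv}
\frac{\partial\cE}{\partial\Gamma_x}=-4\,\Re\langle\bar\phi_x,S^*\phi_x\rangle
=2\big(\|\phi_x\|^2+\|S^*\phi_x\|^2-\|D_x\|^2\big),
\end{equation}
and
\begin{align}
4\sum_x\Gamma_x\big(\|\phi_x\|^2+\|S^*\phi_x\|^2\big)
&=\tr f^2-\|S^*\bar fS\|_2^2\notag\\
&=2\cE-\|f+S^*\bar fS\|_2^2\le2\cE .\label{sumrule}
\end{align}
Thus $\cE$ is nonnegative and grows at most linearly with the absorption. The gain
comes from the vectors $D_x$, which cannot be small at resonant sites.

\begin{lemma}\label{site}
Let $\E_{\!x}$ be the average over $V(x)$. Then
$\E_{\!x}\|D_x\|^2\ge c\,\omega_x^2\,\E_{\!x}\|\phi_x\|^2$, where $c>0$ depends
only on $g$.
\end{lemma}

\begin{proof}
Write $\zeta=G_{xx}$. By \eqref{schur}, $\psi_x=\zeta\psi$ and
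$S=S'+2i\zeta\psi\psi^T$, where $\psi$ and $S'$ do not depend on $V(x)$. Put
$\phi=\bar f\psi$. Then
\[
D_x=\bar\zeta\bar\phi+\zeta S'^*\phi-2i|\zeta|^2\langle\psi,\phi\rangle\bar\psi .
\]
Since $-2i|\zeta|^2=(\bar\zeta-\zeta)/\Im\Sigma_x$, we have
$D_x=\bar\zeta X+\zeta X'$, with $X$ and $X'$ independent of $V(x)$ and
\[
\bar X=\phi+\frac{\langle\psi,\phi\rangle}{\Im\Sigma_x}\,\psi .
\]
Here $\langle\psi,\phi\rangle$ is real, because $\bar f$ is Hermitian. So the cross
term in $\|\bar X\|^2$ is nonnegative, and $\|X\|\ge\|\phi\|$.

Give $J$ the probability measure proportional to $|\zeta|^2g(v)\,dv$. Under it, the
mean of $\|(\bar\zeta/\zeta)X+X'\|^2$ is at least
$\mathrm{Var}(\bar\zeta/\zeta)\|X\|^2$. Therefore
\[
\E_{\!x}\|D_x\|^2\ge\mathrm{Var}(\bar\zeta/\zeta)\,\E_{\!x}\|\phi_x\|^2 .
\]
Now $|d\arg\zeta/dv|=|\zeta|^2\,\Im\Sigma_x$. Hence $\arg\zeta$ ranges over an
interval of length $\omega_x$, on which its density is at least
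$g_-/(g_+\omega_x)$. So the variance is at least
$(g_-/g_+)(1-\omega_x^{-2}\sin^2\omega_x)\ge c\,\omega_x^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gain}]
Choose $0\le\theta_x\le1$, depending only on the layer, which equals $1$ on the
middle third of the slab, vanishes within distance $h/3$ of its ends, and changes by
at most $2/h$ between adjacent layers. Keep the frames fixed and put
\[
\Gamma_x=\eta e^{s\theta_x},\qquad0\le s\le\log\Lambda .
\]
Let $\Phi(s)=\E\cE$ and
\[
a_x=2\Gamma_x\E\|\phi_x\|^2,\qquad a_x'=2\Gamma_x\E\|S^*\phi_x\|^2,\qquad
b_x=2\Gamma_x\E\|D_x\|^2 .
\]
Then $a_x'\le a_x$ and $b_x\le4a_x$. By \eqref{deriv} and \eqref{sumrule},
\[
\Phi'=\sum_x\theta_x(a_x+a_x'-b_x),\qquad\sum_x(a_x+a_x')\le\Phi .
\]

Each component of $\phi_y$ has the form $(G\xi)(y)$, with $\xi$ nonrandom and
supported in the first and last layers. If $h$ is large and $\theta_x>0$, then $B(x)$
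avoids these layers, and $\Gamma_x\le2\Gamma_y$ for $y\in B(x)$.
Proposition~\ref{reson} with $\varepsilon=1/(4|B|)$, followed by Lemma~\ref{site},
gives
\[
a_x\le\sum_{y\in B(x)}\Big(Cb_y+\frac{a_y}{2|B|}\Big).
\]
Multiply by $\theta_x$, use $\theta_x\le\theta_y+2L/h$, and sum over $x$. We obtain
\[
\sum_x\theta_xb_x\ge4c_0\sum_x\theta_xa_x-C\Phi/h ,
\]
with $c_0\in(0,\frac14)$ independent of $\Lambda$. For large $h$ it follows that
$\Phi'\le(1-2c_0)\Phi+C\Phi/h\le(1-c_0)\Phi$. Thus
\begin{equation}\label{gron}
\Phi(0)\ge\Lambda^{c_0-1}\Phi(\log\Lambda).
\end{equation}

Now let $\sigma=\E\ts\rho\ts^*$, computed at $s=0$, so that $0\le\sigma\le1$. Take
$f=\rho\oplus(-\bar\sigma)$, and put
\[
m=\|\rho\|_2^2+\|\sigma\|_2^2,\qquad
\mathcal T=\tr(\sigma\ts\rho\ts^*),\qquad
\mathcal R=\tr(\bar\rho\,\rs\rho\,\rs^*)+\tr(\sigma\rs'\bar\sigma\rs'^*).
\]
The block form \eqref{FL} gives $\cE=m+\mathcal R-2\mathcal T$, and
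$\mathcal R\ge0$. For $f_+=\rho\oplus\bar\sigma$ it gives
$\mathcal R+2\mathcal T=\tr(\bar f_+Sf_+S^*)\le m$. Therefore
\[
m-2\mathcal T\le\cE\le2(m-2\mathcal T).
\]
At $s=0$ we have $\E\mathcal T=\|\sigma\|_2^2$, so
$0\le\Phi(0)\le2(\|\rho\|_2^2-\|\sigma\|_2^2)$. This settles the case
$\|\rho\|_2\le4\sqrt{n_*}$.

At $s=\log\Lambda$, Lemmas~\ref{basic} and \ref{match} give
$\E\sv(\ts,\frac12)\le n_*$. Splitting $\ts$ at the singular value $\frac12$, we find
\[
\mathcal T=\|\sigma^{1/2}\ts\rho^{1/2}\|_2^2
\le\tfrac12\|\rho\|_2\|\sigma\|_2+2\,\sv(\ts,\tfrac12).
\]
Hence $\Phi(\log\Lambda)\ge m/2-4n_*$. If $\|\rho\|_2\ge4\sqrt{n_*}$, this is at
least $\|\rho\|_2^2/4$, and \eqref{gron} gives
$\|\sigma\|_2^2\le(1-2\gamma)\|\rho\|_2^2$.
\end{proof}

\section{An upper bound on the number of open channels}

For an even integer $M\ge32$ put
\[
\delta=1/M,\qquad\Lambda=16M,\qquad\gamma=\Lambda^{c_0-1}/16 .
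\]
Since $c_0>0$, we can fix $M$ so large that
\begin{equation}\label{Mbig}
\gamma M\ge64\log M .
\end{equation}
In particular $32\delta^2\le\gamma/4$. For an integer $K\ge2$, let
\[
\cL=3K-1+3K/M,\qquad\delta_K=\delta^{3K-1}e^{-\gamma K/8}.
\]

\begin{proposition}\label{chain}
Let $h\ge h_0(\Lambda)$, $\ell=Mh$ and $z=E+i\eta$, with $|E|\le E_2$ and
$\Lambda\eta\le\Gamma_*$. Put
\[
n_1=\E\nu_\ell(z,\delta),\qquad n_2=\E\nu_{\ell/2}(z,\delta),\qquad
n_3=\E\nu_h(E+i\Lambda\eta,\delta).
\]
Then, with an absolute constant $C$,
\[
\E\nu_{\cL\ell}(z,\delta_K)\le
CK\big(n_1+e^{-\gamma K/2}n_2+e^{\gamma K/2}\sqrt{n_2n_3}\big).
\]
\end{proposition}

\begin{proof}
Divide the slab of length $\cL\ell$ into consecutive slabs
\[
\mathcal B_0,\ \mathcal A_1,\ \mathcal B_1,\ \dots,\ \mathcal B_{K-1},\
\mathcal A_K,\ \mathcal B_K .
\]
Each $\mathcal A_k$ has length $3h$. The buffers $\mathcal B_0$ and $\mathcal B_K$
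have length $K\ell$, and the other buffers have length $\ell$. At the ends of each
buffer use its matched frames, and let $m_k$ be its transmission matrix. These frames
also define the scattering matrix $S_k$ of $\mathcal A_k$, with transmission block
$\ts_k$. Conditionally on the potential in the buffers, the frames are nonrandom and
the $S_k$ are independent.

\emph{Step 1: removing the open channels of the buffers.} Define $\tilde m_k$ by
replacing with zero the singular values of $m_k$ which exceed $\delta$, if $0<k<K$, or
$\delta^K$, if $k=0,K$. Let $n_0$ be the total number of singular values removed. By
Lemmas~\ref{basic} and \ref{match}, $\E n_0\le3Kn_1$.

Consider the linear relations between the wave amplitudes in which each $m_k$ is
replaced by $\tilde m_k$. The part from $\mathcal A_1$ to $\mathcal A_K$ is uniquely
solved by the series $\sum_{n\ge0}\mathbf S(\mathbf M\mathbf S)^n$. Here
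$\mathbf S=\bigoplus S_k$, and $\mathbf M$ carries outgoing amplitudes across the
inner buffers, so that $\|\mathbf M\|\le\delta$. Let $\Xi$ be the block of this series
which leads from the left end to the right end. Only $n\ge K-1$ contribute to it, so
$\|\Xi\|\le2\delta^{K-1}$. The whole modified chain has transmission matrix
$\tilde\ts=\tilde m_K\Xi\,\tilde m_0$. All four blocks of its scattering matrix have
norm at most $2\delta^{2K}\le\frac12$.

A solution of \eqref{ef} obeys the modified relations if the amplitudes entering each
buffer from the left and right are annihilated by $m_k-\tilde m_k$ and its transpose,
respectively. These are $2n_0$ linear conditions. For such a solution, with incoming
amplitudes $(w,w')$,
\[
j_{\cL\ell}\le2\|\tilde\ts w\|^2-\tfrac12\|w'\|^2,\qquad
j_0\ge\tfrac12\|w\|^2-\tfrac12\|w'\|^2 .
\]
Hence $j_{\cL\ell}-\delta_K^2j_0\le2\|\tilde\ts w\|^2-\frac12\delta_K^2\|w\|^2$, and
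\begin{equation}\label{st1}
\nu_{\cL\ell}(z,\delta_K)\le2n_0+\sv(\tilde\ts,\delta_K/2).
\end{equation}

\emph{Step 2: reduction to a Hilbert--Schmidt norm.} Let $\rho$ and $\sigma$ be the
spectral projections of $\tilde m_0\tilde m_0^*$ and $\tilde m_K^*\tilde m_K$,
respectively, for the eigenvalues above $\delta^{4K}$. Each end buffer consists of $2K$
slabs of length $\ell/2$, so
\begin{equation}\label{pop}
\E\|\rho\|_2^2\le2Kn_2,\qquad\E\|\sigma\|_2^2\le2Kn_2 .
\end{equation}
The matrix $\tilde\ts-\tilde m_K\sigma\Xi\rho\,\tilde m_0$ has norm at most
$2\delta^{3K}\|\Xi\|\le\delta_K/4$. Therefore
\begin{equation}\label{st2}
\sv(\tilde\ts,\delta_K/2)\le16\,\delta_K^{-2}\delta^{4K}\|\sigma\Xi\rho\|_2^2
=16\,e^{\gamma K/4}\delta^{-2(K-1)}\|\sigma\Xi\rho\|_2^2 .
\end{equation}

\emph{Step 3: summing over reflections.} Expanding the series gives
$\Xi=\sum_\pi\Xi_\pi$, where $\pi$ runs over the nearest neighbor walks from $1$ to $K$
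in $\{1,\dots,K\}$. The product $\Xi_\pi$ contains a block of $S_k$ for each visit to
$k$, and a factor of norm at most $\delta$ for each step. A walk with $r$ backward steps
has $n=K-1+2r$ steps, and there are at most $\binom nr$ such walks. At least $K-2r$
indices $k$ are not an endpoint of a backward step. Each of them is visited once and
contributes the single factor $\ts_k$.

Let $\E'$ denote expectation conditional on the buffers. To estimate
$\E'\|\sigma\Xi_\pi\rho\|_2^2=\E'\tr(\sigma\Xi_\pi\rho\,\Xi_\pi^*)$, condition also on
the $\mathcal A_k$ for which $k$ is an endpoint of a backward step. The mean of
$\delta^{-2n}\Xi_\pi\rho\,\Xi_\pi^*$ is then obtained from $\rho$ by applying maps
$X\mapsto\E'\ts_kX\ts_k^*$, alternating with conjugations by fixed contractions. All
these maps preserve $0\le X\le1$, and the conjugations do not increase $\|X\|_2$. By
Proposition~\ref{gain}, in which $n_*\le n_3$,
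\[
\E'\|\sigma\Xi_\pi\rho\|_2^2\le\delta^{2n}e^{2\gamma r}\mathcal N,\qquad
\mathcal N=\|\sigma\|_2\big(e^{-\gamma K}\|\rho\|_2+4\sqrt{n_3}\big).
\]
We use Minkowski's inequality, $e^\gamma\le2$, and $\binom nr\le(1+s)^ns^{-r}$ with
$s=16\delta^2\le1$. This gives
\[
\big(\E'\|\sigma\Xi\rho\|_2^2\big)^{1/2}
\le\delta^{K-1}\sqrt{\mathcal N}\sum_{r\ge0}\binom{K-1+2r}{r}(2\delta^2)^r
\le2e^{16\delta^2K}\delta^{K-1}\sqrt{\mathcal N}.
\]
So the expectation of \eqref{st2} is at most $64e^{\gamma K/2}\,\E\mathcal N$. By
\eqref{pop}, $\E\mathcal N\le2Ke^{-\gamma K}n_2+4\sqrt{2Kn_2n_3}$. Together with
\eqref{st1}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chan}]
Let $q$ be large, to be fixed below, and let $K=\lceil2(q+b)/\gamma\rceil$. Put
\[
A=(1+1/M)\cL,\qquad A'=3K-1+\frac{\gamma K}{8\log M}.
\]
Then $\delta_K=\delta^{A'}$ and $A\le3K-1+7K/M$. By \eqref{Mbig},
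$A+K/M\le A'\le4K$. So the constant in Lemma~\ref{resc} is at most $32MK$. The point is
that $A/\cL$ exceeds $1$ by an amount independent of $q$.

We show by induction on $\ell\ge2$ that, for a suitable $\ell_0$,
\begin{equation}\label{ind}
\E\nu_\ell(E+i\eta,\delta)\le N\eta^{-q}(\ell_0/\ell)^{q+b}
\end{equation}
whenever $0<\eta\le1$ and $|E|\le E_1+\ell^{-1/2}$. This implies the theorem, since
$\delta\le\frac12$. For $\ell\le\ell_0$ it holds because $\nu\le N$.

Let $\ell'>\ell_0$, $0<\eta'\le1$ and $|E'|\le E_1+(\ell')^{-1/2}$. By
Lemma~\ref{basic} iii), we may assume that $\eta'\le C_\delta/\ell'$. Put
\[
h=\lfloor\ell'/(M\cL)\rfloor,\qquad\ell=Mh,\qquad\eta=A\eta' .
\]
Suppose that $\ell_0$ is large enough, depending on $q$. Then $h\ge h_0(\Lambda)$,
$\Lambda\eta\le\min\{1,\Gamma_*\}$ and $(\ell')^{q+b}\le2(\cL\ell)^{q+b}$. Moreover,
$|E-E'|\le D\eta$ implies $|E|\le E_1+\ell^{-1/2}\le E_2$.

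Let $\bar n$ be the right-hand side of \eqref{ind}. At these energies $E$, the
induction hypothesis gives
\[
n_1\le\bar n,\qquad n_2\le2^{q+b}\bar n,\qquad n_3\le16^{-q}M^b\bar n .
\]
We have $e^{q+b}\le e^{\gamma K/2}\le e^{q+b+1}$ and $e\sqrt2<4$. So
Proposition~\ref{chain} yields $\E\nu_{\cL\ell}(E+i\eta,\delta_K)\le C_2K\bar n$, where
$C_2$ depends only on $M$ and $b$. By Lemmas~\ref{basic} and \ref{resc},
\[
\E\nu_{\ell'}(E'+i\eta',\delta)\le32C_2MK^2\bar n
\le\frac{64C_2MK^2\cL^b}{(1+1/M)^q}\,N(\eta')^{-q}(\ell_0/\ell')^{q+b}.
\]
Since $K$ and $\cL$ grow linearly in $q$, the fraction is at most $1$ for large $q$. We
fix such a $q$, and then $\ell_0$. This closes the induction.
\end{proof}

\section{Dynamical bounds}

We use three known estimates. The first two hold for every potential: the
Combes--Thomas estimate and the ballistic bound,
\begin{equation}\label{CT}
\|e^{c\eta|x|}(H-z)^{-1}\delta_0\|\le2/\eta,\qquad
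\|e^{|x|}e^{-itH}\delta_0\|\le e^{C|t|}.
\end{equation}
Here $0<\eta\le\min\{1,\mathrm{dist}(z,\sigma(H))\}$, and $c,C$ depend only on $d$. The
third is localization at the spectral edges, which holds for any bounded, compactly
supported density; see \cite{ASFH} and \cite[Section 7]{St}. It states that there are
$E_1\in(0,E_*)$ and $C,c>0$ such that
\begin{equation}\label{edge}
\E|\langle\delta_x,(H-E-i\eta)^{-1}\delta_0\rangle|^{1/2}\le Ce^{-c|x|}
\qquad(E_1\le|E|\le E_*,\ \eta>0).
\end{equation}
(Conjugation by $(-1)^{x_1+\dots+x_d}$ reduces the upper edge to the lower one.)

\begin{proof}[Proof of Theorem~\ref{green}]
By \eqref{CT}, we may assume that $\eta$ is small. By symmetry, it suffices to bound the
sum over $x_1\ge R$. Write $z=E+i\eta$.

Let $|E|\le E_1$. Apply Theorem~\ref{chan} with $b=4d+2$, and put
\[
\beta_0=1-\frac1{q+b},\qquad W=\lceil\eta^{-4}\rceil,\qquad
\ell=\lceil\eta^{-\beta_0}\rceil .
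\]
Then $\E\nu_\ell(z,\frac12)\le C\eta\le\frac12$. Let $H_W$ be the operator on the
cylinder, and let $u=(H_W-z)^{-1}\delta_0$. By \eqref{flux}, for $n\ge0$,
\[
0\le j_n=\eta\sum_{x_1>n}|u(x)|^2\le1/\eta .
\]
Divide the layers $n\ge1$ into slabs of length $\ell$. Independently, each has no open
channel with probability at least $\frac12$. Across such a slab the flux drops by a
factor of at least $4$, and it never increases. Hence
\begin{equation}\label{cyl}
\E\sum_{x_1>k\ell}|u(x)|^2\le\eta^{-2}(5/8)^k .
\end{equation}

Couple the two models so that their potentials agree for $|x|\le W/3$. Let
$\tilde u=(H-z)^{-1}\delta_0$, and let $\chi$ be the indicator of $|x|\le W/4$. Then
$(H_W-z)\chi\tilde u=\delta_0+[\Delta,\chi]\tilde u$. By \eqref{CT},
\[
\|u-\chi\tilde u\|+\|(1-\chi)\tilde u\|\le C\eta^{-2}e^{-c\eta W/4}\le Ce^{-\eta^{-2}}.
\]
As $R\le\eta^{-2}$, this and \eqref{cyl} give the required bound.

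For $E_1\le|E|\le E_*$ the bound follows from \eqref{edge}, since the Green function is
at most $1/\eta$.

Finally let $E\le-E_*$; the case $E\ge E_*$ is symmetric. Let $U$ be the shift in the
first coordinate, and $H_a=e^{ax_1}He^{-ax_1}$ for $|a|\le1$. For a unit vector
$\varphi$, put $s=\langle\varphi,(H+E_*)\varphi\rangle$. Then
$s\ge\|(1+U)\varphi\|^2$, so $|\Im\langle\varphi,U\varphi\rangle|\le\sqrt s$. Hence
$\langle\varphi,(H_a-z)\varphi\rangle$ has real part at least $s-Ca^2$, and imaginary
part of modulus at least $\eta-C|a|\sqrt s$. If $|a|\le c\sqrt\eta$, one of these is at
least $\eta/2$, and so $\|(H_a-z)^{-1}\|\le2/\eta$. Analytic continuation in $a$, as in
\cite{CT}, gives $\|e^{c\sqrt\eta\,x_1}\tilde u\|\le2/\eta$. This suffices, because
$\beta_0>\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As in \cite{DT2}, we avoid time averaging by a contour integral. Let $\mathcal C$ be the
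boundary of the rectangle $|\Re z|\le E_*+1$, $|\Im z|\le1/T$. Then
\[
e^{-itH}\delta_0=-\frac1{2\pi i}\oint_{\mathcal C}e^{-itz}(H-z)^{-1}\delta_0\,dz ,
\]
and $|e^{-itz}|\le e$ on $\mathcal C$ for $|t|\le T$. By the Cauchy--Schwarz inequality,
\[
\sup_{|t|\le T}P(R,t)\le C\oint_{\mathcal C}\sum_{|x|\ge R}
|\langle\delta_x,(H-z)^{-1}\delta_0\rangle|^2\,|dz| .
\]
Use Theorem~\ref{green} on the upper side, complex conjugation on the lower side, and
\eqref{CT} on the vertical sides. For $R\le T^2$ we obtain
\[
\E\sup_{|t|\le T}P(R,t)\le CT^2\exp(-cR/T^{\beta_0}).
\]
Fix $\beta\in(\beta_0,1)$. If $T$ is large and $T^\beta\le R\le T^2$, this implies
\eqref{maineq}. If $R\le T^\beta$, then \eqref{maineq} holds because $P\le1$. If
$R\ge T^2$, or if $T$ is bounded, the ballistic bound in \eqref{CT} gives
$P(R,t)\le e^{2CT-2R}\le C'e^{-R}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mom}]
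Let
\[
Y_T=\sup_{|t|\le T}\sum_xe^{|x|/(2T^\beta)}|(e^{-itH}\delta_0)(x)|^2 .
\]
Summing \eqref{maineq} over shells of width $T^\beta$ gives $\E Y_T\le C$. Also
$M_p(t)\le C_pT^{\beta p}Y_T$ for $|t|\le T$. This proves the first claim. By the
Borel--Cantelli lemma, almost surely $Y_{2^k}\le k^2$ for all large $k$, which proves
the second.
\end{proof}

\end{document}
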